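\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{notation}{Notation}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Lie}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cU}{\mathcal U}
\newcommand{\sB}{\mathsf B}
\newcommand{\sT}{\mathsf T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator*{\Res}{Res}

\begin{document}
\title[Black hole instability]{Variational approach to nonlinear instabilities of rotating black holes and the dynamical Kerr bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
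We give a variational criterion for the nonlinear instability of rotating vacuum black holes. For any non-extremal Myers--Perry black hole, a single compactly supported axisymmetric perturbation of negative canonical energy produces a growing mode and nonlinear instability. We verify the criterion in every dimension $D\ge6$ whenever one angular momentum is large compared with the mass. There is no restriction on the other angular momenta or on the distance to extremality. This proves the dynamical Kerr bound conjectured by Emparan and Myers, at the nonlinear level and for the whole non-extremal family.
\end{abstract}
\maketitle

\section{Introduction}

Black holes are the basic equilibria of general relativity, and their stability depends strongly on the dimension. In four dimensions the mass bounds the angular momentum, and the subextremal Kerr family is stable by the recent works \cite{Hi,Sz}. In six or more dimensions the Myers--Perry black holes \cite{MP} can carry arbitrarily large angular momentum at fixed mass. Emparan and Myers \cite{EM} conjectured that a bound is nevertheless enforced by the dynamics: a black hole that spins too fast should be unstable.

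Our aim is to prove this for the nonlinear Einstein equations and for arbitrary spins. We first pass from negative energy to nonlinear instability, and then show that fast rotation forces negative energy.

We consider the vacuum equations $\Ric(g)=0$ in dimension $D=2n+1+\nu\ge4$, where $\nu\in\{0,1\}$. Put $d=D-1$ and write $x=(w_1,\dots,w_n,x_0)\in\mathbb C^n\times\R^\nu$, with $w_I=\rho_Ie^{i\phi_I}$. Given $\mu>0$ and real $a_I$, define $r>0$ by $\sum\rho_I^2/(r^2+a_I^2)+\nu x_0^2/r^2=1$, and set
\begin{gather*}
\alpha_I=\frac{a_I}{r^2+a_I^2},\qquad \Pi=\prod(r^2+a_I^2),\qquad W=\frac{\mu r^{2-\nu}}{\Pi},\\
F=1-\sum\alpha_I^2\rho_I^2=|\nabla_x r|^{-2},\qquad \vartheta=\sum\alpha_I\rho_I^2\,d\phi_I .
\end{gather*}
The Myers--Perry metric is
\begin{equation}\label{MP}
g=-dt^2+|dx|^2+\frac WF(dt-\vartheta)^2+\frac{WF}{1-W}\,dr^2 .
\end{equation}
Its mass $M$ is a positive multiple of $\mu$, and its angular momenta are $J_I=2a_IM/(D-2)$. It is a non-extremal black hole if $W=1$ has a largest root $r_+>0$ and this root is simple. The exterior $\{r>r_+\}$ is globally hyperbolic, with Cauchy surface $\Sigma=\{t=0\}$.

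Put $d\tau=dt+W\,dr/(1-W)$ and add $\alpha_IW\,dr/(1-W)$ to $d\phi_I$. In the resulting coordinates $(\tau,x)$,
\begin{equation}\label{KS}
g=-d\tau^2+|dx|^2+\frac WF(d\tau-\vartheta+F\,dr)^2 .
\end{equation}
Our domain is $\mathcal M=\{r\ge r_0\}$, where $r_0<r_+$ is close to $r_+$. The surfaces $\tau=\mathrm{const}$ and $r=r_0$ are spacelike, and future causal curves exit through $r=r_0$. So wave equations on $\mathcal M$ need no boundary condition.

\begin{notation}
A tensor is \emph{invariant} if it is preserved by the rotations $\Phi_I=\partial_{\phi_I}$. All perturbations are invariant. We write $\dot\gamma=\Lie_{\partial_t}\gamma$, and $\sT_t$ is the pull-back by time translation. A tensor is \emph{even} or \emph{odd} according to its sign under the isometry $\iota:(t,\phi)\mapsto(-t,-\phi)$ of \eqref{MP}.
\end{notation}

\begin{notation}
$\|u\|_{s,l}=\|r^lu\|_{H^s(r\ge r_0)}$, in the components of \eqref{KS}. The space $\cS$ consists of the invariant, $\tau$-independent tensors with all these norms finite. The space $\cQ_\lambda$ consists of finite sums $\sum\tau^je^{\lambda\tau}u_j$ with $u_j\in\cS$. The symbol $O(e^{b\tau})$ refers to $\tau\to-\infty$ and to every norm $\|\partial_\tau^i\cdot\|_{s,l}$.
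\end{notation}

Let $h,K,N,\beta$ be the metric, second fundamental form, lapse and shift of $\Sigma$, and let $\pi=\sqrt h\,(K-h\tr K)$. The constraint densities are
\[
\cH=\frac{|\pi|^2-(\tr\pi)^2/(d-1)}{\sqrt h}-\sqrt h\,R_h,\qquad
\cH_i=-2\partial_j(\pi^{jk}h_{ki})+\pi^{jk}\partial_ih_{jk}.
\]
Freeze $N$ and $\beta$. The functional $H=\int(N\cH+\beta^i\cH_i)$ is defined on compactly supported variations of $(h,\pi)$, and the black hole is a critical point. The \emph{canonical energy} is $E=\frac12H''$. Let $\ind(g)$ be the supremum of the dimensions of subspaces on which $E$ is negative definite, among smooth compactly supported invariant solutions $(\delta h,\delta\pi)$ of the linearized constraints.

Let $\cO$ be the space of smooth odd solutions of the linearized equations in the exterior with spatially compact support. The growth rate is given by the variational problem
\begin{equation}\label{Lam}
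\Lambda^2=\sup\{-E(\dot\gamma):\gamma\in\cO,\ E(\gamma)=1\}.
\end{equation}
A \emph{mode of rate} $\lambda>0$ is a real linearized solution $\gamma\in\cQ_\lambda$ on $\mathcal M$ such that $\dot\gamma=\lambda\gamma$ for $r\ge r_+$, and which is not of the form $\Lie_\xi g$ in the exterior.

\begin{theorem}\label{T1}
Let $g$ be a non-extremal Myers--Perry black hole with $\ind(g)\ge q\ge1$. Then $0<\Lambda<\infty$. There are $q$ modes, independent modulo gauge, with rates in $(0,\Lambda]$, and one of them has rate $\Lambda$.
\end{theorem}

Nonlinear instability must be measured modulo diffeomorphisms and changes of the black hole parameters. We measure the failure of stationarity. For $R$ large and a metric $g'$ on $\cU=\{|\tau|<R,\ r_++1/R<r<R\}$, let
\[
\mathcal N(g')=\inf\{\|\Lie_\xi g'\|_{L^2(\cU)}:\ g'(\xi,\xi)\le-1\text{ on }\cU\cap\{r>R-1\}\}.
\]
This vanishes on every stationary metric, in any coordinates, provided the closed outer shell lies outside the ergoregion.

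\begin{theorem}\label{T2}
Every non-extremal Myers--Perry black hole with $\ind(g)\ge1$ is nonlinearly unstable. There are $R,\eps_0>0$ such that, for any $s,l$ and any small $\delta>0$, there is a smooth vacuum metric $g^\delta$ on $\mathcal M\cap\{0\le\tau\le T^\delta+R\}$ with
\[
\|(g^\delta-g)(0)\|_{s+1,l}+\|\partial_\tau g^\delta(0)\|_{s,l}\le\delta,
\qquad\text{but}\qquad \mathcal N(\sT_{T^\delta}g^\delta)\ge\eps_0 .
\]
Here $T^\delta=(1+o(1))\Lambda^{-1}|\ln\delta|$.
\end{theorem}

\begin{theorem}\label{T3}
For each $D\ge6$ and $q\ge1$ there is $B=B(D,q)$ such that every non-extremal Myers--Perry black hole with
\[
\max_I|J_I|\ge B\,M^{(D-2)/(D-3)}
\]
has $\ind(g)\ge q$. In particular it has at least $q$ growing modes and is nonlinearly unstable.
\end{theorem}

\begin{remark}
The difference $g^\delta-g$ decays faster than any power of $r$, so the data have the mass and angular momenta of $g$. The region in which stationarity fails is the same, up to isometry, for all $\delta$.
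\end{remark}

\begin{remark}
The constant $B$ comes from a compactness argument and is not computed. Exactly extremal black holes are not covered, and we make no claim about the end state.
\end{remark}

Gregory and Laflamme \cite{GL} discovered the instability of black strings and branes, and Collingbourne \cite{Co} proved the existence of growing modes for the five-dimensional string. Emparan and Myers \cite{EM} observed that a rapidly spinning horizon flattens into a brane. They stated their bound for one spin and extended the heuristic argument to several. The onset of instability was located numerically in \cite{DFMS,DMS}, and the nonlinear evolution was simulated in \cite{FKLT}. Santos \cite{Sa} recently separated the equations for one spin and computed growth rates.

The energy criterion goes back to Figueras, Murata and Reall \cite{FMR} and to Hollands and Wald \cite{HW}. The latter showed that a perturbation of negative energy cannot settle down, and that thermodynamically unstable branes carry such perturbations. Hollands and Ishibashi \cite{HI} found negative energy on certain extremal black holes, by transplanting data from the near-horizon geometry. Prabhu and Wald \cite{PW} proved positivity of the kinetic energy. They deduced exponential growth when a \emph{time derivative} of a solution has negative energy. These results are linear and do not produce modes. We know of no earlier proof of nonlinear instability for a Myers--Perry black hole.

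Our plan is adapted from Hwang's work on magnetohydrodynamics \cite{Hw}, which builds on \cite{HG,Gr}. One finds the sharp growth rate from an energy principle, tests the principle with localized functions, and uses a dominant mode to start an approximate solution of high order. Three obstacles are specific to gravity. The operator is self-adjoint only on a quotient with a very weak norm, whereas the nonlinear problem needs modes that are smooth across the horizon. The constraints must hold at every order. Finally, the limiting branes may rotate, be extremal, or even be singular.

Section 2 sets up the variational framework, and Section 3 proves Theorem \ref{T1}. Section 4 treats branes and ultraspinning black holes and proves Theorem \ref{T3}. Section 5 constructs approximate and exact solutions, and Section 6 proves Theorem \ref{T2}.

We record some standard identities. Let $\sB\gamma=\operatorname{div}\gamma-\frac12d\tr\gamma$ and $(L\gamma)_{ab}=\Box\gamma_{ab}+2R_{acbd}\gamma^{cd}$, and identify vectors with one-forms. On a vacuum background,
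\begin{gather}
2D\!\Ric(\gamma)=-L\gamma+\Lie_{\sB\gamma}g,\qquad \sB L=\Box\sB,\qquad \sB\Lie_\xi g=\Box\xi,\label{id}\\
\nabla\nabla\xi=\mathrm{Riem}*\xi+\nabla(\Lie_\xi g)*1,\label{prol}
\end{gather}
where $*$ denotes universal linear combinations of contractions.

\section{The variational framework}

From \eqref{MP} one finds $N\sqrt h=1$, $\beta=-\sum\omega^I\Phi_I$, and
\[
\omega^I=\frac{\alpha_IW}{F+W(1-F)},\qquad K=\frac1{2N}\sum(d\omega^I\otimes\Phi_I^\flat+\Phi_I^\flat\otimes d\omega^I).
\]
Thus $\tr K=0$ and $R_h=|K|^2$. In the coordinate $\varsigma=\sqrt{r-r_+}$, the tensors $h$, $K$, $d\omega^I/N$ and the positive function $N/\varsigma$ are smooth up to $\varsigma=0$.

Let $\Omega(Z,Z')=\int(\delta\pi\cdot\delta'h-\delta'\pi\cdot\delta h)$ for linearized data $Z,Z'$. We identify a solution with its data on $\Sigma$, and call the data of $\Lie_\xi g$ \emph{gauge data}. We use the following standard properties \cite{Mo,FH,HW}. In each pairing, both arguments satisfy the linearized constraints and at least one has compact support.
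\begin{enumerate}
\item Compactly supported data launch a solution with spatially compact support. It can be put in the gauge $\sB\gamma=0$.
\item $\Omega$ is conserved in time and vanishes when one argument is gauge data.
\item $E(\gamma,\gamma')=\frac12\Omega(\gamma,\dot\gamma')$. Hence $E$ is conserved and gauge invariant, and $\partial_t$ is skew for $E$.
\item Even and odd data are $E$-orthogonal, since $\iota$ preserves $H$.
\end{enumerate}
If $j$ denotes the reflection $\phi\mapsto-\phi$ of $\Sigma$, then $\iota$ acts on data by $(h,\pi)\mapsto(j^*h,-j^*\pi)$.

\begin{lemma}\label{Kill}
Consider a metric \eqref{MP} on a region $r>r_*$ where $W<1$, or its product with a flat factor $|dz|^2+|dy|^2$. On a connected open set, a Killing field commuting with all $\Phi_I$ and $\partial_y$ is a constant combination of $\partial_t,\Phi_I,\partial_y$, plus a Euclidean Killing field in $z$.
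\end{lemma}

\begin{proof}
The field $\xi$ preserves $|\Phi_I|^2$ and $|\mathrm{Riem}|^2$. For large $r$ these are asymptotic, with derivatives, to $\rho_I^2$ and to a negative power of $|x|$ times a nonzero constant. By analyticity their differentials span those of $X=(\rho,x_0)$ on a dense open set. So $\xi$ has no $X$-component there.

Let $A,A'$ range over $t,\phi,y$. The $X$-components of Killing's equation show that $\xi$ is independent of $X$. The $tA$-components give $\partial_t\xi^A=0$. The $zA'$-components give $\partial_z\xi^A=-g^{At}\partial_t\xi^z$, and both derivatives vanish because $g^{tt}$ is not constant. This proves the claim on an open set, and \eqref{prol} propagates it.
\end{proof}

Part (a) of the next lemma is the positivity theorem of \cite{PW}, which we reprove in the form we need. Part (b) will remove the time derivative from their criterion.

\begin{lemma}\label{pos}
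Let $P$ be odd and $Q$ even, both smooth, compactly supported solutions of the linearized constraints. Then
\[
\text{\rm(a)}\ \ E(P)\ge0,\qquad\text{\rm(b)}\ \ |\Omega(P,Q)|\le C_Q\,E(P)^{1/2}.
\]
\end{lemma}

\begin{proof}
A smooth invariant $j$-odd symmetric tensor is a sum of symmetric products of the forms $\rho_I^2d\phi_I$ with smooth invariant $j$-even one-forms. We have $\Phi_I^\flat=\rho_I^2d\phi_I+(W/F)\alpha_I\rho_I^2\vartheta$, and $\sum\alpha_I\Phi_I^\flat$ is a positive multiple of $\vartheta$. So odd data can be written as
\begin{align*}
\delta h&=\sum(A^I\otimes\Phi_I^\flat+\Phi_I^\flat\otimes A^I),\\
\delta\pi&=\sqrt h\,p-\sum(\Phi_I\otimes\pi(A^I)+\pi(A^I)\otimes\Phi_I),
\end{align*}
with $A^I$ and $p$ smooth, invariant and $j$-even.

They are tangent to the curve obtained by pulling back $(h,\pi+\eps\sqrt h\,p)$ by the unimodular bundle map $\mathrm{Id}+\eps\sum\Phi_I\otimes A^I$. Along this curve the scalar curvature changes by the Kaluza--Klein term
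\[
-\tfrac{\eps^2}4|dA|_\Phi^2,\qquad |dA|^2_\Phi=\sum h(\Phi_I,\Phi_J)(dA^I)_{ij}(dA^J)^{ij}.
\]
The density $\beta^i\cH_i$ equals $-2\sum\pi(d\omega^I,\Phi_I^\flat)$ up to a divergence, and this does not change. Cross terms between $\pi$ and $p$ vanish by parity. Therefore $E(P)=\mathcal K(P)$, where
\begin{equation}\label{kin}
\mathcal K(P)=\int N\Big(|p|^2-\frac{(\tr p)^2}{d-1}+\frac14|dA|_\Phi^2\Big)\,d\mathrm{vol}_h .
\end{equation}
Moreover $\tr p=(1-d)\,\delta(\tr K)$.

Let $Z_u$ be the gauge data of an invariant normal displacement $u$. It is odd, with $A^I=u\,d\omega^I/N$ and $\delta(\tr K)=\Delta_hu-|K|^2u$. It satisfies
\[
|p|+|dA|_\Phi\le C(|\nabla^2u|+r^{-1}|\nabla u|+r^{-2}|u|).
\]
By Lax--Milgram and Hardy's inequality we can choose $u$, vanishing at $\varsigma=0$, so that $P-Z_u$ has $\tr p=0$. This $u$ is smooth up to $\varsigma=0$, and $u/r,\nabla u,\nabla^2u\in L^2$.

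Gauge invariance gives $\mathcal K(P,Z_u)=0$, and $\mathcal K(Z_u,Z_{\chi u})=0$ for every compactly supported invariant cutoff $\chi$. Let $\chi\to1$. The error at infinity tends to zero by the $L^2$ bounds. For a cutoff at $\varsigma\sim\eta$, we have $Z_{\chi u}-\chi Z_u=O(1/\eta)$ on a set of volume $O(\eta)$ where $N=O(\eta)$. Hence $\mathcal K(Z_u)=0$, and
\begin{equation}\label{kin2}
E(P)=\mathcal K(P-Z_u)=\int N\big(|p|^2+\tfrac14|dA|^2_\Phi\big)\,d\mathrm{vol}_h,
\end{equation}
where $(A,p)$ now belong to $P-Z_u$. This proves (a).

For (b), choose a shell $U=\{r_1<r<r_2\}$, with $r_1>r_+$, containing the support of $Q$. Then
\[
\Omega(P,Q)=\Omega(P-Z_u,Q)=\int\sqrt h\,p\cdot\delta h_Q+\ell(A),
\]
where $|\ell(A)|\le C\sum\|\rho_IA^I\|_{L^2(U)}$. Also $\ell(d\chi)=0$ for invariant functions $\chi^I$, since $(A,p)=(d\chi,0)$ is the gauge data of $\sum\chi^I\Phi_I$.

Replace the plane of $w_I$ by $\R^4$. Then $A^I$ becomes a smooth one-form on a simply connected shell in $\R^{d+2}$, and the weight $\rho_I^2$ is absorbed into Lebesgue measure. Hodge theory on that shell gives an invariant $\chi^I$ with
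\[
\|\rho_I(A^I-d\chi^I)\|_{L^2(U)}\le C\|\rho_I\,dA^I\|_{L^2(U)} .
\]
Since $h(\Phi_I,\Phi_J)\ge\operatorname{diag}(\rho_I^2)$ as matrices, (b) follows from \eqref{kin2}.
\end{proof}

\section{The linear growth rate $\Lambda$}

Let $\cP$ be either $L$, or $\Box$ on one-forms. Write $\cP(\sigma)=e^{-\sigma\tau}\cP e^{\sigma\tau}$ on $\tau$-independent tensors, and define $\sB(\sigma)$ likewise. For $e(\tau)=\|U\|_{s+1,l}+\|\partial_\tau U\|_{s,l}$, the usual energy estimate reads
\begin{equation}\label{en}
e(\tau)\le Ce^{C(\tau-\tau_1)}e(\tau_1)+C\int_{\tau_1}^\tau e^{C(\tau-\tau')}\|\cP U\|_{s,l}\,d\tau',
\end{equation}
with $C=C(s,l)$. The next lemma uses the red-shift effect, in the manner of \cite{DR,Va,Wa}.

\begin{lemma}\label{res}
If $r_0$ is close enough to $r_+$, then $\cP(\sigma):\cS\to\cS$ has an inverse $R(\sigma)$ which is meromorphic in $\operatorname{Re}\sigma>0$. Its polar parts have finite rank, and it has no poles for large $\operatorname{Re}\sigma$.
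\end{lemma}

\begin{proof}
We claim that for some $s_0$, all $s\ge s_0$, all $l$ and $\operatorname{Re}\sigma>0$, there are $C,R'$ with
\begin{equation}\label{ap}
\|u\|_{s+1,l}\le C\big(\|\cP(\sigma)u\|_{s,l}+\|u\|_{H^s(r\le R')}\big),\qquad u\in\cS .
\end{equation}
On the components of an invariant tensor, $\Phi_I$ acts as a constant matrix. So by \eqref{KS} we may take the principal part of $\cP(\sigma)$ to be $\Delta_x-WF(\nabla_x r\cdot\partial_x)^2$. This is elliptic for $r>r_+$. At infinity $\cP(\sigma)$ tends to the invertible operator $\Delta_x-\sigma^2$. Thus \eqref{ap} holds with the left side restricted to $r\ge r_++\eta/2$, where $\eta=r_+-r_0$. It remains to estimate a cutoff $v$ of $u$ supported in $r<r_++\eta$.

Use coordinates $\theta$ on the ellipsoids $r=\mathrm{const}$ which are constant along their orthogonal trajectories. With $b=1-W$,
\[
F\cP(\sigma)=b\,\partial_r^2+2\sigma W\partial_r+\operatorname{div}_\theta(G\nabla_\theta)+B_1\partial_r+B_2\cdot\nabla_\theta+B_0(\sigma).
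\]
Here $G(r,\theta)$ is positive definite, and $B_1,B_2$ do not depend on $\sigma$. Let $Y=\|\cP(\sigma)v\|_{H^s}+\|v\|_{H^s}$. Differentiating the equation $i$ times in $r$ and using ellipticity in $\theta$, we get, for $i\le s-1$,
\begin{equation}\label{tan}
\|\partial_r^iv\|_{L^2_rH^{s+1-i}_\theta}\le C\|b\,\partial_r^{i+2}v\|_{L^2_rH_\theta^{s-1-i}}+C_{s,\sigma}Y.
\end{equation}
For $i=s-1$ the constant $C$ is independent of $s$ and $\sigma$.

The function $w=\partial_r^sv$ satisfies
\[
bw_{rr}+(sb'+2\sigma W+B_1)w_r+\operatorname{div}_\theta(G\nabla_\theta w)+B_2\cdot\nabla_\theta w=f .
\]
The only term of order $s+1$ in $f$, apart from the source, is $-s\operatorname{div}_\theta(G_r\nabla_\theta\partial_r^{s-1}v)$. By \eqref{tan} and $|b|\le C\eta$, we have $\|f\|\le Cs\eta\|w_r\|+C_{s,\sigma}Y$ in $L^2$.

Fix $\kappa$ with $\kappa G+G_r\ge G$. Multiply by $e^{\kappa(r-r_+)}\bar w_r$, integrate, and take real parts. Both boundary terms at $r_0$ are nonnegative, because $b(r_0)<0$. The term containing $\sigma$ is nonnegative too. Since $b'(r_+)>0$, we obtain
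\[
(cs-Cs\eta-C)\|w_r\|^2+c\|\nabla_\theta w\|^2\le C_{s,\sigma}Y\|w_r\|,
\]
with $c,C>0$ independent of $s,\sigma$ and small $\eta$. Fix $\eta$ small, and then $s_0$ large. This bounds $\partial_r^{s+1}v$ and $\nabla_\theta\partial_r^sv$. Downward induction in \eqref{tan} proves \eqref{ap}.

Complete $\cS$ in the norms $\|u\|_{s+1,l}+\|\cP(0)u\|_{s,l}$ and $\|u\|_{s,l}$. Since $\cP(\sigma)-\cP(0)$ has order one, $\cP(\sigma)$ is a holomorphic family between these spaces. By \eqref{ap} it has finite-dimensional kernel and closed range.

For large $\operatorname{Re}\sigma$ it is injective, by \eqref{en} applied to $e^{\sigma\tau}u$. It also has dense range, as one sees from the Laplace transforms of forward solutions, using \eqref{en} with $s+1$. The index is constant on the half-plane, so it is zero, and the analytic Fredholm theorem applies. The inverses for different $(s,l)$ agree on $\cS$ for large $\operatorname{Re}\sigma$, and hence everywhere.
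\end{proof}

\begin{lemma}\label{gauge}
If $\lambda>0$ and $\gamma\in\cQ_\lambda$ is pure gauge in the exterior, then $\gamma=\Lie_\xi g$ on $r\ge r_+$ for some $\xi\in\cQ_\lambda$.
\end{lemma}

\begin{proof}
By averaging, $\gamma=\Lie_\xi g$ in the exterior with $\xi$ invariant. For large $i$, $(\partial_\tau-\lambda)^i\xi$ is Killing, and so independent of $\tau$ by Lemma \ref{Kill}. After subtracting a Killing field, $\xi$ is $e^{\lambda\tau}$ times a polynomial in $\tau$.

Along rays, \eqref{prol} is a linear ODE for $(\xi,\nabla\xi)$ with smooth coefficients on $r\ge r_0$. It extends $\xi$ smoothly to $\mathcal M$. Since $\mathrm{Riem}=O(r^{-3})$, it also bounds all derivatives of $\xi$ by one power of $r$. Finally,
\[
2\partial_\tau\xi_\tau=\gamma_{\tau\tau}+\Gamma*\xi,\qquad \partial_\tau\xi_i=\gamma_{\tau i}-\partial_i\xi_\tau+\Gamma*\xi,\qquad\Gamma=O(r^{-2}).
\]
The operator $\partial_\tau$ is invertible on $e^{\lambda\tau}$ times polynomials. So these equations improve the power by two, and we iterate.
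\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
\textbf{Step 1: spectral representation.} As in \cite{PW}, complete the complexification of $\cO$, modulo null vectors, in the product $E$. The operator $\partial_t^2$ is symmetric and real, so it has a self-adjoint extension $\cA$. For $\gamma\in\cO$, the curve $C_t\gamma=\frac12(\sT_t+\sT_{-t})\gamma$ lies in $\cO$ and solves $\partial_t^2C_t\gamma=\cA C_t\gamma$. Applying bounded spectral projections gives $C_t\gamma=\cosh(t\sqrt\cA)\gamma$. Since $(\sT_t-\sT_{-t})\gamma$ is even,
\begin{equation}\label{sp}
E(\gamma',\sT_t\gamma)=\int\cosh(t\sqrt\zeta)\,dm_{\gamma',\gamma}(\zeta),\qquad\gamma,\gamma'\in\cO,
\end{equation}
where $m_{\gamma',\gamma}$ is the spectral measure of $\cA$.

\textbf{Step 2: $1_{(0,\infty)}(\cA)$ has rank at least $q$.} By Lemma \ref{pos}(a), taking even parts gives a $q$-dimensional space of even solutions on which $E$ is negative definite. Let $\gamma\ne0$ lie in it, so that $\dot\gamma\in\cO$. It suffices to show $1_{(0,\infty)}(\cA)\dot\gamma\neq0$.

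Suppose otherwise. Then $C_t\dot\gamma$ is bounded, and so is $\psi(t)=\Omega(C_t\dot\gamma,\gamma)$, by Lemma \ref{pos}(b). We have $\psi(0)=-2E(\gamma)>0$, $\psi'(0)=0$ and $\psi''=2E(C_t\dot\gamma,\dot\gamma)$. Thus
\[
\psi(t)=\psi(0)+2\int_{\zeta\le0}\frac{1-\cos(t\sqrt{|\zeta|})}{|\zeta|}\,dm_{\dot\gamma,\dot\gamma}(\zeta)\ge\psi(0).
\]
Boundedness excludes an atom at $\zeta=0$. So the averages of $C_t\dot\gamma$ over $[0,T]$ tend to zero in norm as $T\to\infty$. By Lemma \ref{pos}(b) the averages of $\psi$ tend to zero, which is a contradiction.

\textbf{Step 3: the positive spectrum consists of poles.} Let $\gamma\in\cO$, and put it in the gauge $\sB\gamma=0$. Let $\chi(t)$ vanish for $t\le-2$ and equal $1$ for $t\ge-1$. Then $f=L(\chi\gamma)$ and $V=\sB(\chi\gamma)$ have compact support in the exterior.

Let $u$ be the forward solution of $Lu=f$ on $\mathcal M$. By uniqueness, $u=\chi\gamma$ in the exterior. By \eqref{id} and uniqueness, $\sB u=V$ on $\mathcal M$. The Laplace transform $\hat u(\sigma)=R(\sigma)\hat f(\sigma)$ in $\tau$ continues meromorphically to $\operatorname{Re}\sigma>0$.

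By \eqref{en}, the left side of \eqref{sp} grows at most exponentially. So $m_{\gamma,\gamma}$ has support bounded above. The functional $E(\gamma',\cdot)$ is a compactly supported distribution. For large real $\sigma$ we therefore have
\begin{equation}\label{St}
\int\frac{\sigma\,dm_{\gamma',\gamma}(\zeta)}{\sigma^2-\zeta}=E(\gamma',e^{\sigma\tau}\hat u(\sigma))+\text{an entire function}.
\end{equation}
By Stieltjes inversion, the part of $m_{\gamma,\gamma}$ in $(0,\infty)$ is carried by the squares of the real poles of $R$. Since $\cO$ is dense, the positive spectrum of $\cA$ is discrete in $(0,\infty)$ and bounded above. It is nonempty by Step 2.

Its maximum is $\Lambda^2$. Indeed $-E(\dot\gamma)=E(\gamma,\cA\gamma)$, which gives one inequality. For the other, take $\gamma$ with a nonzero component in the top eigenspace. The Rayleigh quotient of $C_t\gamma$ tends to the top eigenvalue as $t\to\infty$.

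\textbf{Step 4: modes.} Fix an eigenvalue $\lambda^2>0$, and put
\[
\gamma_\lambda=\Res_{\sigma=\lambda}e^{\sigma\tau}\hat u(\sigma)\in\cQ_\lambda .
\]
Since $\hat f$ and $\hat V$ are entire, $L\gamma_\lambda=0$ and $\sB\gamma_\lambda=0$. So $\gamma_\lambda$ is a real linearized solution. The left side of \eqref{St} has at most a simple pole at $\lambda$. Writing $\mathsf N=\partial_\tau-\lambda$, we get
\[
E(\gamma',\gamma_\lambda)=\tfrac12m_{\gamma',\gamma}(\{\lambda^2\}),\qquad E(\gamma',\mathsf N^i\gamma_\lambda)=0\quad(i\ge1).
\]
Let $\mathcal V$ be the span of all $\mathsf N^i\gamma_\lambda$, for $i\ge0$ and $\gamma\in\cO$, modulo the elements that are pure gauge in the exterior. It is finite-dimensional by Lemma \ref{res}. The functionals $E(\gamma',\cdot)$ descend to $\mathcal V/\mathsf N\mathcal V$. Hence
\[
\dim\ker\mathsf N|_{\mathcal V}=\dim\mathcal V/\mathsf N\mathcal V\ge\operatorname{rank}1_{\{\lambda^2\}}(\cA).
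\]
If $\gamma_*$ represents a nonzero element of the kernel, Lemma \ref{gauge} gives $\mathsf N\gamma_*=\Lie_\xi g$ on $r\ge r_+$, with $\xi\in\cQ_\lambda$. Choose $\xi'\in\cQ_\lambda$ with $\mathsf N\xi'=\xi$. Then $\gamma_*-\Lie_{\xi'}g$ is a mode of rate $\lambda$. Modes of different rates are independent modulo gauge, so Step 2 completes the proof.
\end{proof}

\section{Examples: black branes and ultraspinning black holes}

(1) \emph{Black branes.} Let $g'$ be a metric \eqref{MP} of dimension $d'+1\ge4$, on a region $r>r_*\ge0$ such that
\begin{equation}\label{adm}
W<1\ \text{ for }r>r_*,\qquad \Pi(r_*)=\mu r_*^{2-\nu}.
\end{equation}
This includes extremal black holes and their singular limits with $r_*=0$. The associated brane is $g'+|dz|^2+|dy|^2$, with $z\in\R^m$, $y\in(\R/\mathbb Z)^m$ and $m\ge1$. We count the $y$ among the angles $\phi$.

The next lemma is a compactly supported version of the brane instability of \cite{HW}. It rests on the entropy argument of \cite{GL}: along a scaling family, mass is a concave function of area.

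\begin{lemma}\label{brane}
Every such brane carries smooth, even, compactly supported invariant data which satisfy the linearized constraints and have $E<0$.
\end{lemma}

\begin{proof}
In this proof $h,\pi,N$ and the mass $M$ refer to $g'$. For a function $\varphi(r)$,
\[
I(\varphi)=\int N|\nabla\varphi|^2d\mathrm{vol}_h=c\int(\Pi-\mu r^{2-\nu})r^{\nu-1}\varphi'(r)^2\,dr .
\]
By \eqref{adm} the weight is $O(r-r_*)$, also when $r_*=0$. So a logarithmic cutoff makes $I(\varphi)$ as small as we wish. We take $0\le\varphi\le1$, with $\varphi=0$ near $r_1$ and $\varphi=1$ near $r_2$, where $r_*<r_1<r_2$.

Fix $0\ne f_0\in C_c^\infty(\R^m)$ and put $f=\Delta^2f_0$. For small $k>0$, let $\Theta_\eps$ be the flow of $k^{-1}(\nabla\Delta f_0)(kz)$. Set
\[
G=D\Theta_\eps^TD\Theta_\eps,\quad \mathsf J=\det D\Theta_\eps=1+\eps f(kz)+O(\eps^2),\quad\lambda=\mathsf J^{1/(d'-1)}.
\]
Note that $\int(\mathsf J-1)\,dz=0$. All $z$-integrals below are multiplied by $k^m$.

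We define a curve of data, with parameter $\eps$, in four regions. The term $|dy|^2$ is unchanged throughout.
\begin{itemize}
\item[(a)] For $r\le r_1$, pull back the brane data by $(x,z)\mapsto(x,\Theta_{\eps\chi(r)}(z))$, where $\chi=0$ near $r_*$ and $\chi=1$ near $r_1$.
\item[(b)] For $r_1\le r\le r_2$, take the metric $\lambda^{2\varphi}h+G^{1-\varphi}$ and the momentum $\mathsf J\lambda^{-2\varphi}\pi$.
\item[(c)] For $r\ge r_2$, keep $|dz|^2$. For each fixed $z$, pull back $(\lambda^2h,\lambda^{d'-3}\pi)$ by the time $\ln\lambda$ flow of $-\tilde\chi(r)\,x\cdot\partial_x$, where $\tilde\chi=0$ near $r_2$ and $\tilde\chi=1$ for large $r$. For large $r$ this gives $(h(x/\lambda),\lambda^{-1}\pi(x/\lambda))$, which has mass $\lambda^{d'-2}M$.
\item[(d)] On $1/k\le|x|\le2/k$, interpolate with a cutoff between these data and the background.
\end{itemize}
The curve is smooth and even, and it is a compactly supported variation. Let $Z^0$ be its tangent. Then $E(Z^0)$ is the coefficient of $\eps^2$ in $H$.

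In (a) the constraints vanish identically. In (b)--(d), first omit the terms with $z$-derivatives. The constraints then vanish in (c).

In (b) the momentum constraint vanishes because $\tr\pi=0$. The Laplacian terms in the scalar curvature cancel, because
\[
(d'-1)\ln\lambda^\varphi+\tfrac12\ln\det G^{1-\varphi}=\ln\mathsf J
\]
is independent of $x$. The remaining terms $|K|^2$ and $R_h$ acquire the same factor $\mathsf J\lambda^{-\varphi}$. So $\cH=O(\eps^2|\nabla\varphi|^2)\sqrt h$ in (b).

In (d) we use $h-\delta=O(r^{2-d'})$, $N-1=O(r^{2-d'})$ and $\pi=O(r^{-d'})$. The $x$-integral of $N\cH+\beta^i\cH_i$ is a difference of ADM fluxes. It equals $16\pi M(\lambda^{d'-2}-1)+o(1)$ as $k\to0$, with the error small in $C^2$ as a function of $\lambda$. Here $\lambda^{d'-2}=\mathsf J^\varrho$, with $\varrho=(d'-2)/(d'-1)\in(0,1)$.

Each omitted term contains two $z$-derivatives. Those linear in the second variation integrate to zero in $z$. The others contribute at most $Ck^2\int_{r_1\le r\le 3/k}r^{4-2d'}dx=O(k)$. Therefore
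\[
E(Z^0)=-8\pi M\varrho(1-\varrho)\int f^2+O(I(\varphi))+o(1).
\]
Fix $\varphi$ so that this is at most a negative constant for all small $k$.

It remains to restore the linearized constraints at small cost. On $r\ge r_1$, one integration by parts shows that $E$ is a bounded bilinear form for the norm
\[
|\!|\!|Z|\!|\!|^2=\int(|\nabla\delta h|^2+r^{-2}|\delta h|^2+|\delta\pi|^2).
\]
On that region $|\!|\!|Z^0|\!|\!|=O(1)$. So it suffices to find a correction supported in $r>r_1$ with norm $o(1)$.

The Hamiltonian constraint of $Z^0$ is $F_0(x)f(kz)+k^2F_1(x)(\Delta f)(kz)$. Here $F_0=O(k^{d'})$ is supported in (d), and $F_1=O(r^{2-d'})$ is supported in $r>r_1$, $|x|\le2/k$. The variation of $G$ adds no further term, since it is a Lie derivative in $z$. The $x$-integral of this constraint is $A_0f+A_1\Delta f$, with $A_0,A_1=O(1)$.

First add $\delta h_{y_1y_1}=2\psi$ and $\delta\pi=\psi\pi$, where
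\[
\psi=-\tfrac12k^{d'-2}b(kx)\,(A_0\Delta f_0+A_1f)(kz).
\]
Here $b$ is a fixed radial bump in $\{1<|x|<2\}$, rescaled by a factor $1+o(1)$ so that $k^{d'}\int b(kx)\sqrt h\,dx=1$. This correction has squared norm $O(k^{d'-2})$. It adds $2\sqrt h(\Delta_h+\Delta_z)\psi$ to the Hamiltonian constraint, which becomes
\[
\sum_{i=1}^3\tilde F_i(x)(\Delta^if_0)(kz),\qquad\int\tilde F_i\,dx=0,\qquad|\tilde F_i|\le Ck^2r^{2-d'}.
\]

Next solve $\partial_j(\sqrt h\,c_i^j)=\tilde F_i$ by Bogovskii's formula on dyadic shells. The mass passed from the shell of radius $r$ to the next is $O(k^2r^2)$. We obtain smooth fields $c_i$, compactly supported in $r>r_1$, $|x|<3/k$, with
\[
\|\nabla c_i\|_{L^2}+\|c_i/r\|_{L^2}=O(k^{3/2}).
\]
By averaging they are invariant and $j$-even. Add the mixed components
\[
\delta h_{xz}=\frac1{2k}\sum_ic_i^\flat\otimes(\nabla\Delta^{i-1}f_0)(kz).
\]
They cancel the Hamiltonian constraint, have squared norm $O(k)$, and do not affect the $x$-components of the momentum constraint.

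Those components are $O(k^{d'+1})$ and supported in (d). Their $z$-profiles are combinations of $\Delta f_0$ and $\Delta^2f_0$. Mixed components $\delta\pi^{xz}$ contribute $-2h\cdot\operatorname{div}_z\delta\pi^{xz}$ to them and nothing to $\cH$. So a choice of size $O(k^{d'})$ cancels them, with squared norm $O(k^{d'})$. The $z$-components of the momentum constraint vanish for all even data, by parity. The $y$-components vanish because no mixed $y$-components have been introduced.
\end{proof}

(2) \emph{Transplanting the data.} As in \cite{HI}, we correct the constraints locally, in the spirit of \cite{CS}. Let $U=\{r_1'<r<r_2',\ |z|<R'\}$ be a bounded region of the brane slice, with $r_1'>r_*$.

\begin{lemma}\label{trans}
Let $g_i$ be vacuum metrics near $\overline U$, preserved by $\partial_t$, $\Phi_I$, $\partial_y$ and $\iota$, which converge smoothly to the brane. Let $Z$ be smooth even invariant data, compactly supported in $U$, which solve the linearized constraints of the brane. Then for each $s\ge3$ there are even invariant $Z_i\to Z$ in $H_0^s(U)\times H_0^{s-1}(U)$ which solve the linearized constraints of $g_i$.
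\end{lemma}

\begin{proof}
Let $\mathcal C_i$ be the linearized constraint map, from even invariant data in $H^s_0\times H_0^{s-1}$ to elements of $H_0^{s-2}$ with the corresponding symmetries. Then $\mathcal C_i\to\mathcal C_\infty$ in norm.

The adjoint $\mathcal C_\infty^*$ controls the Hessian of the lapse and the symmetrized gradient of the shift, up to compact terms. Ne\v cas's inequality on Lipschitz domains,
\[
\|v\|_{H^{j}}\le C(\|\nabla v\|_{H^{j-1}}+\|v\|_{H^{j-1}}),\qquad j\in\mathbb Z,
\]
shows that it has closed range. Its kernel consists of the data of Killing fields \cite{Mo}, which here are invariant and odd. By Lemma \ref{Kill} these are spanned by $\partial_t,\Phi_I,\partial_y$. So the range of $\mathcal C_\infty$ is their annihilator.

Choose a finite-dimensional complement $\mathcal Y$ of this range. The map $(Z',v)\mapsto\mathcal C_iZ'+v$, with $v\in\mathcal Y$, is onto for $i=\infty$. Hence it has a uniformly bounded right inverse for large $i$. Solve $\mathcal C_iZ_i'+v_i=-\mathcal C_iZ$, so that $Z_i'\to0$.

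The fields $\partial_t,\Phi_I,\partial_y$ are also Killing for $g_i$, so their data annihilate the range of $\mathcal C_i$. For large $i$ they pair nondegenerately with $\mathcal Y$. Thus $v_i=0$, and $Z_i=Z+Z_i'$ works.
\end{proof}

(3) \emph{Ultraspinning black holes.}

\begin{proof}[Proof of Theorem \ref{T3}]
Suppose there is a sequence of non-extremal black holes with $\ind<q$ and $\max|a_I|/\mu^{1/(D-3)}\to\infty$. We may assume $a_1\ge\dots\ge a_n\ge0$. Define
\[
\ell_m=\big(\mu/(a_1^2\cdots a_m^2)\big)^{1/(D-2m-3)}.
\]
Pass to a subsequence, and let $m$ be the first index for which $a_{m+1}/\ell_m$ stays bounded, the earlier ratios tending to infinity. By assumption $m\ge1$.

Such an index exists, with $m\le n-2+\nu$. Indeed, for that value the horizon equation gives
\[
\mu r_+^{2-\nu}\ge a_1^2\cdots a_m^2\,a_{m+1}^{2-\nu}r_+^{2-\nu},
\]
that is, $a_{m+1}\le\ell_m$. In particular $D-2m\ge4$. Moreover
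\[
(\ell_m/\ell_{m-1})^{D-2m-3}=(\ell_{m-1}/a_m)^2\to0 .
\]
Rescale so that $\ell_m=1$. Then $a_1,\dots,a_m\to\infty$, the other spins are bounded, and the horizon equation gives $r_+\le1$. We may assume that the other spins converge and that $r_+\to r_*$.

Let $g'$ be the metric \eqref{MP} of dimension $D-2m$ with $\mu=1$ and the limiting spins. The horizon equation passes to the limit. Since $\ln W$ is concave in $\ln r$, each $W$ decreases beyond $r_+$. The limit is thus nonincreasing beyond $r_*$, at most $1$, analytic and nonconstant. So \eqref{adm} holds.

For $I\le m$ put $\rho_I=\sqrt{a_I}+z_I$ and $y_I=\sqrt{a_I}\,\phi_I$. On compact sets,
\[
|dw_I|^2\to dz_I^2+dy_I^2,\qquad \frac{\rho_I^2}{r^2+a_I^2}\to0,\qquad\alpha_I\rho_I^2d\phi_I\to0 .
\]
By \eqref{MP}, the metrics converge smoothly to the brane of $g'$ on compact subsets of its region $r>r_*$. Invariant tensors do not depend on $y$. So we may give $y$ period one, which only multiplies $E$ by a positive constant.

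Take $q$ disjointly supported $z$-translates of the data of Lemma \ref{brane}, and apply Lemma \ref{trans} with $s$ large. The energies converge. Far along the sequence we get a $q$-dimensional negative space of compactly supported data of class $H^s\times H^{s-1}$.

To make the data smooth, evolve them in the gauge $\sB\gamma=0$ and mollify in $t$. This changes $E$ arbitrarily little. On invariant tensors $L$ is $\Delta_h-N^{-2}\partial_t^2$ plus first-order terms, so elliptic regularity makes the result smooth. Thus $\ind\ge q$, which is a contradiction.
\end{proof}

\section{Approximate solutions and energy estimates}

Multiples of $\Lambda$ may be poles of the resolvent on one-forms. So the gauge condition is not automatic at higher orders. The next lemma deals with this.

\begin{lemma}\label{solve}
Let $\lambda>0$, and let $f\in\cQ_\lambda$ be a symmetric tensor with $\sB f=0$. Then $D\!\Ric(\gamma)=f$ has a solution $\gamma\in\cQ_\lambda$.
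\end{lemma}

\begin{proof}
Let $R_1$ and $R_2$ be the resolvents of $\Box$ and $L$. We first show that $\sB(\lambda):\cS\to\cS$ is onto. By \eqref{id}, its range contains every $V$ for which $R_1(\sigma)V$ is regular at $\lambda$. So the range is closed and has finite codimension.

A continuous functional annihilating the range defines, after averaging over rotations, a distribution $\xi$ on $\{r>0\}$ supported in $r\ge r_0$. The annihilation says that $e^{-\lambda\tau}\xi$ is a Killing field of \eqref{KS}. It vanishes for $r<r_0$, so it vanishes identically by \eqref{prol}. Hence $\sB(\lambda)$ is onto.

Write $f=\Res_\lambda e^{\sigma\tau}\tilde f(\sigma)$, with $\tilde f$ a polynomial in $(\sigma-\lambda)^{-1}$. The condition $\sB f=0$ says that $\sB(\sigma)\tilde f(\sigma)$ is holomorphic at $\lambda$. By surjectivity we can choose, coefficient by coefficient, a polynomial $S(\sigma)$ such that $\sB(\sigma)(\tilde f-S)$ vanishes at $\lambda$ to the order of the pole of $R_1$. Put
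\[
\gamma=-2\Res_{\sigma=\lambda}e^{\sigma\tau}R_2(\sigma)(\tilde f-S)(\sigma).
\]
Then $L\gamma=-2f$. Also $\sB\gamma=0$, because $\sB(\sigma)R_2(\sigma)=R_1(\sigma)\sB(\sigma)$. Now use \eqref{id}.
\end{proof}

From now on $\gamma_1$ is a mode of rate $\Lambda$. We follow Grenier's scheme \cite{Gr,Hw}, carried to infinite order.

\begin{lemma}\label{app}
There is a smooth invariant metric $g^a=g+\gamma_1+O(e^{3\Lambda\tau/2})$ such that $\Ric(g^a)=O(e^{b\tau})$ for every $b$.
\end{lemma}

\begin{proof}
Suppose $\gamma_i\in\cQ_{i\Lambda}$ have been chosen for $i\le p$, so that $g_p=g+\sum_{i\le p}\gamma_i$ satisfies
\[
\Ric(g_p)=f_{p+1}+O(e^{(p+3/2)\Lambda\tau}),\qquad f_{p+1}\in\cQ_{(p+1)\Lambda}.
\]
This holds for $p=1$ by Taylor expansion. The leading term of the contracted Bianchi identity for $g_p$ is $\sB f_{p+1}=0$. Lemma \ref{solve} gives a real $\gamma_{p+1}$ with $D\!\Ric(\gamma_{p+1})=-f_{p+1}$, and the induction continues.

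Choose cutoffs $\chi_p(\tau)$, equal to $1$ near $-\infty$, with
\[
\|\partial_\tau^i(\chi_p\gamma_p)\|_{s,l}\le2^{-p}e^{(p-1/2)\Lambda\tau}\qquad\text{for }i,s,l\le p .
\]
Then $g^a=g+\sum\chi_p\gamma_p$ has the required properties for $\tau$ sufficiently negative.
\end{proof}

We now solve from $\tau=-\infty$, so that no nonlinear constraint equation has to be solved on a slice. Exponentially converging vacuum solutions were constructed from infinite time, in a different setting, in \cite{DHR}.

\begin{lemma}\label{exact}
For some $\tau_0$ there is a smooth invariant vacuum metric $\tilde g$ on $\mathcal M\cap\{\tau\le\tau_0\}$ with $\tilde g-g^a=O(e^{b\tau})$ for every $b$.
\end{lemma}

\begin{proof}
Let $\tilde g=g^a+w$ and $\Upsilon^c=\tilde g^{ab}(\Gamma(\tilde g)-\Gamma(g^a))^c_{ab}$. The reduced equation $\Ric(\tilde g)=\frac12\Lie_\Upsilon\tilde g$ has the form
\[
\tilde g^{ab}\partial_a\partial_bw=\mathcal F(\tau,x,w,\partial w)+2\Ric(g^a).
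\]
Here $\mathcal F$ is smooth, has bounded derivatives for small $(w,\partial w)$, and vanishes at $(w,\partial w)=0$. Solve it with zero data at $\tau=-T$.

While $w$ is small in $C^2$, the boundary $r=r_0$ remains spacelike. The standard energy and Moser estimates then give, for $e=\|w\|_{s+1,l}+\|\partial_\tau w\|_{s,l}$,
\[
e(\tau)\le C_{s,l}\int_{-T}^\tau\big(e+\|\Ric(g^a)\|_{s,l}\big)\,d\tau'.
\]
For $b>C_{s,l}$, Gronwall's inequality gives $e(\tau)\le Ce^{b\tau}$, with $C$ independent of $T$.

Use this first for one $s>d/2+2$. It closes the smallness assumption on an interval $[-T,\tau_0]$, with $\tau_0$ independent of $T$. The bounds for all $s,l,b$ then hold on the same interval, and the equation controls the higher time derivatives. A subsequence converges as $T\to\infty$, and the limit is invariant.

By the Bianchi identity, $\Box_{\tilde g}\Upsilon+\Ric(\tilde g)\Upsilon=0$. Also $\Upsilon=O(e^{b\tau})$ for all $b$. The estimate \eqref{en} holds for this equation, and letting $\tau_1\to-\infty$ gives $\Upsilon=0$. Hence $\Ric(\tilde g)=0$.
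\end{proof}

\section{Nonlinear instability}

\begin{proof}[Proof of Theorem \ref{T2}]
Take $R$ so large that $\partial_\tau$ is timelike for $r\ge R-1$, and that $\gamma_1$ is not of the form $\Lie_\xi g$ on $\cU$ with $\xi$ invariant. This is possible. Otherwise, by Lemma \ref{Kill}, the fields $\xi$ for increasing $R$ would differ by global Killing fields. They would then patch together, and $\gamma_1$ would be pure gauge in the exterior.

Let $g_T=\sT_{-T}\tilde g$. Smoothly on $\overline\cU$,
\[
g_T=g+e^{-\Lambda T}\gamma_1+O(e^{-3\Lambda T/2}).
\]
We claim that $\mathcal N(g_T)\ge ce^{-\Lambda T}$ for some $c>0$ and all large $T$.

If not, there are admissible fields $\xi_T$, along a sequence $T\to\infty$, with $\|\Lie_{\xi_T}g_T\|_{L^2}=o(e^{-\Lambda T})$. The outer shell is connected, so we may take $\xi_T$ future directed there. The future vectors with $g_T(\xi,\xi)\le-1$ form a convex set. So we may average over rotations and assume $\xi_T$ is invariant. The norms $\|\xi_T\|_{L^2}$ are bounded below, and we divide by them.

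Korn's inequality for the one-forms $g_T(\xi_T,\cdot)$ now bounds $\xi_T$ in $H^1(\cU)$. A subsequence converges weakly in $H^1$ and strongly in $L^2$. The limit $\xi$ is a nonzero invariant Killing field of $g$, with $g(\xi,\xi)\le0$ on the outer shell. By Lemma \ref{Kill}, $\xi=c_0\partial_\tau+\sum c_I\Phi_I$. Since the rotations are spacelike, $c_0\neq0$. Consequently
\[
e^{\Lambda T}\Lie_{\xi_T}g=e^{\Lambda T}\Lie_{\xi_T}g_T-\Lie_{\xi_T}\big(e^{\Lambda T}(g_T-g)\big)\rightharpoonup-\Lie_\xi\gamma_1=-c_0\Lambda\gamma_1
\]
weakly in $L^2(\cU)$.

By Korn's inequality and Rellich's theorem, the map $\xi\mapsto\Lie_\xi g$ from invariant $H^1$ fields to $L^2$ has closed range. So $\gamma_1$ lies in this range, and the corresponding field is smooth by \eqref{prol}. This contradicts the choice of $R$ and proves the claim.

Fix $T_0\ge R-\tau_0$ for which the claim holds, and put $\eps_0=ce^{-\Lambda T_0}$. Since $\gamma_1\in\cQ_\Lambda$, there is an integer $p$ such that
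\[
\|(g_S-g)(0)\|_{s+1,l}+\|\partial_\tau g_S(0)\|_{s,l}\le C_{s,l}S^pe^{-\Lambda S}
\]
for large $S$. Choose $S$ so that the right side equals $\delta$. Then $S=(1+o(1))\Lambda^{-1}|\ln\delta|$. Set $g^\delta=g_S$ and $T^\delta=S-T_0$. The vacuum metric $g^\delta$ is smooth for $\tau\le T^\delta+R$, and
\[
\mathcal N(\sT_{T^\delta}g^\delta)=\mathcal N(g_{T_0})\ge\eps_0 .\qedhere
\]
\end{proof}

\end{document}
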